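# ESTIMATION OF A NONPARAMETRIC TRANSFORMATION MODEL: THE ERROR LAW DECIDES THE CURSE OF DIMENSIONALITY

Claude

*Autonomous unpublished manuscript*

This paper determines how much smoothness is needed to estimate the transformation at the parametric rate in the model $\Lambda(Y)=m(X)+\varepsilon$, when $\Lambda$, $m$ and the law of $\varepsilon$ are all unknown. To each smooth error density we attach an order $\kappa\in\{2,3,\dots,\infty\}$, defined by a linear differential equation. If $m$ has Hölder smoothness $s$ in $d$ variables, root-$n$ estimation of $\Lambda$ is possible for $s>d/(2\kappa)$ and impossible for $s<d/(2\kappa)$. The order is two exactly for normal and log-gamma errors. It is infinite for every symmetric law other than the normal. When it is infinite, our estimator is root-$n$ consistent and asymptotically Gaussian for every $s>0$ and in every dimension. If the regression is learned by an arbitrary algorithm, the critical learning rate is $n^{-1/(2\kappa)}$.

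**1. Introduction.** Box and Cox (1964) proposed to look for a scale on which the response is a regression function plus an independent error. A general form of this idea is the model

$$\Lambda(Y)=m(X)+\varepsilon, \tag{1}$$

in which the increasing function $\Lambda$, the function $m$ of $d$ covariates and the law of $\varepsilon$ are unknown. It contains the proportional hazards and proportional odds models with nonparametric covariate effects, and it is identified under mild conditions [Ekeland, Heckman and Nesheim (2004)]. Linton, Sperlich and Van Keilegom (2008) set it aside because it seemed to offer no relief from the curse of dimensionality. They estimated a parametric $\Lambda$ with a separable $m$ instead.

For linear $m$, Horowitz (1996) and Chen (2002) gave root-$n$ estimators of an unknown $\Lambda$. For unrestricted $m$, Chiappori, Komunjer and Kristensen (2015) and Colling and Van Keilegom (2019) reached the same rate. Their estimators differentiate a $d$-variate kernel smoother, and they require a number of derivatives that grows at least linearly with $d$. To our knowledge, it was not known whether any such condition is necessary.

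We show that the answer depends on the error density $f$. Let $D$ denote differentiation. Define the *order* $\kappa=\kappa(f)$ as one plus the smallest degree of a real polynomial $Q$ such that

$$Q(D)f(t)=t\,f(t)\qquad\text{or}\qquad Q(D)f(t)=e^{\alpha t}f(t)\ \text{ for some real }\alpha\neq0, \tag{2}$$

and put $\kappa=\infty$ if there is no such polynomial. Our main result is that the critical smoothness of $m$ for root-$n$ estimation of $\Lambda$ is $d/(2\kappa)$.

| Error law | Order $\kappa$ | Critical smoothness |
|---|---|---|
| Normal | $2$ | $d/4$ |
| Log-gamma, including Gumbel (proportional hazards) | $2$ | $d/4$ |
| Sum of $j$ i.i.d. Gumbel variables | $j+1$ | $d/(2j+2)$ |
| Logistic (proportional odds), Student, any nonnormal symmetric law | $\infty$ | $0$ |

Thus the curse of dimensionality affects the transformation only for exceptional error laws, and the two most classical specifications are the worst cases. The estimator does not need to know $f$ or $\kappa$.

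Several ingredients have precedents.

- Our starting value is the derivative ratio of Horowitz (1996).
- Orthogonality to several nuisance derivatives goes back to Waterman and Lindsay (1996); see Bonhomme, Jochmans and Weidner (2026). Mackey, Syrgkanis and Zadik (2018) and Jin, Mackey and Syrgkanis (2025) found that normal treatment noise obstructs it in the partially linear model. Those papers have finite-dimensional targets.
- Taylor expansions evaluated at independent copies of an estimator are used by Koltchinskii and Li (2023), and are related to the higher-order influence functions of Robins et al. (2008).
- The threshold $d/4$ and moment-matching priors are familiar from variance estimation [Wang et al. (2008), Aronow and Lopatto (2026)].
- In the Gumbel case, our lower bound reflects the known confounding of frailty with duration dependence [see Elbers and Ridder (1982)].

What is new is the order (2), an inversion formula that recovers an entire function from an imprecise index, and the matching bounds.

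Section 2 treats identification, Section 3 defines the estimator, and Section 4 states the main theorems. Section 5 compares them with existing methods. Assumptions and proofs are in Appendices A and B.

**2. Identification from an imprecise index.** Let $F$ be the distribution function of $\varepsilon$, and normalize $\Lambda(0)=0$, $\Lambda(1)=1$. Put

$$r(x)=P(Y>0\mid X=x),\qquad L(v)=-F^{-1}(1-v).$$

Then $m=L(r)$ and $P(Y\le y\mid X)=H(y,r(X))$, where $H(y,v)=F(\Lambda(y)-L(v))$. Therefore

$$-\partial_yH(y,v)/\partial_vH(y,v)=\Lambda'(y)/L'(v). \tag{3}$$

This identifies $\Lambda$ when the index $r$ is known. The difficulty is that $r$ can be estimated only slowly.

Suppose that $m(x)$ is within $\delta$ of a working value $\mu$. Perturb $z=\Lambda(y)$ to $z+u(z)$, and $F$ to $F+g$. Up to $O(\delta^{k+1})$ and product terms, the conditional distribution function changes by

$$f(z-\mu)u(z)+g(z-\mu)+\sum_{j=1}^kc_j(x)F^{(j)}(z-\mu).$$

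We want to recover $u$ whatever $g$ and the $c_j$ are. This turns out to be possible precisely for $k<\kappa$, which leaves a bias of order $\delta^\kappa$.

PROPOSITION 2.1. *Under Assumption A.2, $\kappa\ge2$, and $\kappa$ is invariant under affine changes of $\varepsilon$. Moreover:*

(i) *The first equation in (2) holds only for normal $f$.*

(ii) *$\kappa=2$ if and only if $\varepsilon$ is normal or an affine function of the logarithm of a gamma variable.*

(iii) *$\kappa=\infty$ if $f$ is symmetric and not normal, or if $f$ does not extend to an entire function.*

(iv) *A sum of $j$ i.i.d. Gumbel variables has $\kappa=j+1$.*

We now construct the inversion formula. Fix an integer $k\ge1$, a window $I=(-A,A)$, and the interval $J$ of Assumption A.3. Let $\chi$ and $\omega$ be $C^\infty$ probability densities on $\mathbb R$ that are positive exactly on $I$ and on the interior of $J$, respectively. Put $q_j=f^{(j)}/f$.

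For $v\in J$, let $\Pi_v$ be the orthogonal projection in $L_2(\chi)$ onto the span of $q_j(\cdot-L(v))$, $0\le j<k$. We regard its values as functions on all of $\mathbb R$. Define

$$B=\int\Pi_v\,\omega(v)\,dv,\qquad B_0h=Bh-\int h\chi,\qquad R=B_0(\mathrm{Id}-B_0)^{-1},$$

with the inverse taken in $L_2(\chi)$. Let $\partial=\partial_z+L'(v)^{-1}\partial_v$. The operators $\Pi_v$ and $R$ have smooth kernels with respect to $\chi(z')\,dz'$. Integration by parts therefore gives a smooth kernel $\mathcal K$, vanishing for $v\notin J$, such that for all smooth $S$

$$\int\big[\{R(\mathrm{Id}-\Pi_v)-\Pi_v\}\,\partial S(\cdot,v)\big](z)\,\omega(v)\,dv=\int\!\!\int_I\mathcal K(z,z',v)S(z',v)\,dz'\,dv .$$

Let $\mathcal Nu(z)=u(z)-(1-z)u(0)-zu(1)$. For a locally bounded function $U$, put $S=U/f(\cdot-L(v))$ and

$$\mathcal A_vU=\mathcal N\Big[z\mapsto\omega(v)S(z)+\int_0^z\Big\{-\Big(\frac{\omega}{L'}\Big)'(v)\,S(t)+\int_I\mathcal K(t,z',v)S(z')\,dz'\Big\}dt\Big]. \tag{4}$$

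This operator involves no derivative of $U$, and it vanishes for $v\notin J$.

PROPOSITION 2.2. *Let Assumption A.2 hold and let $k<\kappa$. For all sufficiently large $A$, and for every $A>0$ if $f$ is real analytic, $\mathcal A_v$ is well defined and*

$$\mathcal A_v\big[F^{(j)}(\cdot-L(v))\big]=0,\qquad 1\le j\le k, \tag{5}$$

$$\int\mathcal A_v\big[f(\cdot-L(v))\,u+g(\cdot-L(v))\big]\,dv=\mathcal Nu\qquad\text{for all smooth }u,g. \tag{6}$$

*On any compact set of $z$, the same holds with $(F,L)$ replaced throughout by any smooth pair that is close enough to it in $C^{k+2}$ on a suitable compact set. The coefficients in (4), and their first derivatives in $v$, depend continuously on the pair in this norm.*

**3. Estimating the transformation.** We observe $n$ i.i.d. copies of $(X,Y)$ and consider two settings. In setting (H), $m$ is Hölder of smoothness $s$ on $[0,1]^d$. In setting (B), an estimator $\hat r$ of $r$, computed from independent data, is supplied as a black box.

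Fix $k\ge1$ and $\gamma\in(1/(2k+2),1/2)$, with $\gamma<s/d$ in setting (H). Put

$$\delta=n^{-\gamma},\qquad\rho=n^{-\lambda},\qquad a=\rho^{1/3},\qquad b=a^{1/(2k+2)},\qquad\ell\asymp\big(\rho^{-2}n^{-1}\log^3n\big)^{1/d},$$

where $1/\ell$ is an integer. The constant $\lambda>0$ is so small that, for large $n$,

$$\delta\le\rho^4,\qquad(\delta/\rho)^{k+1}\le n^{-1/2},\qquad\text{and, in setting (H),}\quad\ell^s\le\delta. \tag{7}$$

Fix an integer $M$ with $b^M\le1/n$. Let $K$ be a $C^\infty$ kernel on $[-1,1]$ with integral one and vanishing moments of orders $1,\dots,M$, and put $K_b=K(\cdot/b)/b$. Let $\beta$ be a $C^\infty$ function, positive exactly on $(-1,1)$ and zero elsewhere, with $\sum_l\beta(\cdot-l)=1$. Any quantity that is undefined is set to zero.

3.1. *Averages over the index.* We need an estimator $\mathbb S\Psi$ of $E\Psi(Y,V)$, where $\Psi(y,v)$ is smooth in $v$ and the working index $V$ is close to $r(X)$. Each stage below uses fresh blocks of $\lfloor n/\log n\rfloor$ observations, and $\mathbb P_n$ denotes the average over the current block. The very last average uses all the remaining $n-o(n)$ observations.

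In setting (B), put $V=\hat r(X)$ and $\mathbb S\Psi=\mathbb P_n\Psi(Y,V)$.

In setting (H), partition $[0,1]^d$ into cubes of side $\ell$. From an additional block, take the first $(M+1)N$ observations in each cube, where $N=\lceil\rho^{-2}\rceil$, and split them into $M+1$ equal groups. In each group regress $1(Y>0)$ on the polynomials of degree less than $s$. Set the fit to zero if the Gram matrix of the rescaled monomials has an eigenvalue below $1/\log n$. This gives piecewise polynomial fits $\hat r_0,\dots,\hat r_M$. Define

$$\mathbb S\Psi=\mathbb P_n\sum_{j=0}^M\frac1{j!}\,\partial_v^j\Psi(Y,\hat r_0(X))\prod_{l=1}^j(\hat r_l-\hat r_0)(X). \tag{8}$$

The working index is now $V=\bar r(X)$, where $\bar r$ is the expectation of a fit. It is not observed, but (8) behaves as if it were. Only the bias of the fits matters, and this bias is nearly as small as $n^{-s/d}$.

3.2. *Starting values.* Let $\check H(y,v)$ be the local polynomial regression of degree $M$ of $1(Y\le y)$ on $V$ at $v$, with weights $\beta((V-v)/b)$ and with all sample moments computed by $\mathbb S$. Convolve it with $K_b$ in both arguments, and let $\check\varrho(y,v)$ be the resulting estimate of the left side of (3). With $v_0$ the midpoint of $J$, put

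$$\check\Lambda(y)=\frac{\int_0^y\check\varrho(t,v_0)\,dt}{\int_0^1\check\varrho(t,v_0)\,dt},\qquad\check L(v)=\int_{v_0}^v\frac{dv'}{\int_0^1\check\varrho(t,v')\,dt},\qquad\tilde L=K_b*\check L .$$

Next let $\beta_l(v)=\beta(v/a-l)$, and define the inverse density weight

$$w(v)=\sum_{l:\ \mathrm{dist}(al,J)\le a}\frac{a\,\beta_l(v)}{\mathbb S\beta_l}.$$

3.3. *The orthogonal update.* Repeat the following round $M+1$ times, and call the final output $\hat\Lambda$.

1. Let $\tilde\Lambda$ be $K_b*\check\Lambda$, rescaled affinely so that $\tilde\Lambda(0)=0$ and $\tilde\Lambda(1)=1$. Let $\tilde\Lambda^{-1}$ be its inverse on the largest interval around zero on which $\tilde\Lambda'>0$.

2. Estimate the distribution of the residual by
$$\hat F(t)=\mathbb S\Big[\omega(v)\int K_b(t+\tilde L(v)-z)\,1\{y\le\tilde\Lambda^{-1}(z)\}\,dz\Big]\Big/\ \mathbb S[\omega(v)].$$

3. Let $\hat{\mathcal A}_v$ be the operator (4) built from $(\hat F,\tilde L)$. Put
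$$\Psi_z(y,v)=w(v)\,\hat{\mathcal A}_v\big[1\{y\le\tilde\Lambda^{-1}(\cdot)\}-\hat F(\cdot-\tilde L(v))\big](z),\qquad\hat u(z)=\mathbb S\Psi_z ,$$
and replace $\check\Lambda$ by $\tilde\Lambda+\hat u\circ\tilde\Lambda$.

**4. Asymptotic properties.** To compare upper and lower bounds we need uniformity. Fix $\gamma_0>0$, and take $\lambda\le\gamma_0$. A *local sequence* at $(\Lambda,m,f)$ is a sequence of triples $(\Lambda_n,m_n,f_n)$ that satisfy Assumptions A.1 and A.2, with the same law of $X$, such that

- $\Lambda_n\to\Lambda$ and $f_n\to f$ with all derivatives, uniformly on compact sets;
- $\sup_n\|m_n\|_{C^s}<\infty$, and $\|m_n-m\|_\infty\le n^{-\gamma_0}$ for large $n$.

Write $P_n$ for the corresponding law of the sample. Below, $\mathcal Y$ is any compact interval, $A$ is as in Proposition 2.2, and $p$ is the density of $r(X)$. Define

$$\psi_y(X,Y)=\frac1{p(r(X))}\,\mathcal A_{r(X)}\big[1\{\Lambda(Y)\le\cdot\}-F(\cdot-m(X))\big](\Lambda(y)),$$

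with $\psi_y=0$ when $r(X)\notin J$. These functions are bounded and have mean zero.

THEOREM 4.1. *Let Assumptions A.1–A.4 hold, and let $s>d/(2\kappa)$. Take for $k$ the smallest positive integer with $k+1>d/(2s)$. Then, in setting (H),*

$$\sup_{y\in\mathcal Y}\Big|\hat\Lambda(y)-\Lambda(y)-\frac1n\sum_{i=1}^n\psi_y(X_i,Y_i)\Big|=o_p(n^{-1/2}). \tag{9}$$

*Hence $\sqrt n(\hat\Lambda-\Lambda)$ converges weakly in $\ell^\infty(\mathcal Y)$ to a centered Gaussian process with covariance $E\psi_y\psi_{y'}$. Moreover, there is a constant $C$ such that, along every local sequence and for all $t>0$,*

$$\limsup_nP_n\Big(\sqrt n\sup_{\mathcal Y}|\hat\Lambda-\Lambda_n|>t\Big)\le C/t. \tag{10}$$

THEOREM 4.2. *Let Assumptions A.1–A.3 hold, with $X$ in an arbitrary measurable space. Suppose that for some $1\le k<\kappa$ and some $\gamma'>1/(2k+2)$,*

$$\|\hat r-r\|_{L_{k+1}(P_X)}=O_p(n^{-\gamma'}).$$

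*Then the estimator of setting (B), with $\gamma<\gamma'$, satisfies (9).*

THEOREM 4.3. *Let Assumptions A.1, A.2, A.4 and B.1 hold. Let $\kappa<\infty$, $s<d/(2\kappa)$, $\gamma_0<1/(2\kappa)$ and $y\notin\{0,1\}$. For every sequence of estimators $T_n$ and every $t>0$, there is a local sequence such that*

$$\liminf_nP_n\big(\sqrt n\,|T_n-\Lambda_n(y)|>t\big)\ge1/3 .$$

*It can be chosen so that $\|m_n-m\|_{C^s}\to0$ and $\|r_n-r\|_\infty\le n^{-\gamma_0}$ for large $n$, where $r_n$ is the index under $P_n$.*

REMARKS. 1. Theorems 4.1 and 4.3 identify $d/(2\kappa)$ as the critical smoothness. If $\kappa=\infty$, Theorem 4.1 applies to every $s>0$ and every $d$.

2. In Theorem 4.3, $T_n$ may use the fixed function $r$, which is a black box with uniform error at most $n^{-\gamma_0}$. So the exponent $1/(2\kappa)$ in Theorem 4.2 cannot be lowered. If $\kappa=\infty$, any polynomial uniform rate for $\hat r$ is enough.

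3. Unless $f$ is normal, the alternatives in Theorem 4.3 change the error law only by a scale factor. In particular, the lower bound $d/4$ holds within the proportional hazards model.

4. The empirical covariance of the summands in the last average consistently estimates $E\psi_y\psi_{y'}$. This follows from the proofs of Lemma A.1 and Theorem 4.1.

**5. Comparison with existing methods.** The kernel estimators cited in the Introduction need the smoothness of both $m$ and the covariate density to grow with $d$. Theorem 4.1 needs no smoothness of the covariate density and at most $s>d/4$, whatever the error law. The price is that we take the two univariate functions $\Lambda$ and $f$ to be infinitely differentiable. No moment of $\varepsilon$ is required.

Theorem 4.2 also removes the parametric form of $\Lambda$ from the additive model of Linton, Sperlich and Van Keilegom (2008). Suppose that the additive components lie in a given $C^s$ ball with $s>1/2$, and the link $L^{-1}$ in a given ball of smooth functions. Then $r$ belongs to a class with uniform entropy $O(\epsilon^{-1/s})$. Least squares over this class has $L_2$ rate $n^{-s/(2s+1)}$ [van de Geer (2000); see also Horowitz and Mammen (2007)]. This is faster than $n^{-1/4}$, so Theorem 4.2 applies with $k=1$ for every error law.

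We do not settle the boundary case $s=d/(2\kappa)$ or the exact rate below it, and we make no claim of efficiency. The estimator was designed to locate the threshold, and its finite-sample behavior has not been studied.

## APPENDIX A: UPPER BOUNDS

**A.1. Assumptions.**

A.1 $\Lambda$ is a $C^\infty$ bijection of $\mathbb R$ with $\Lambda'>0$, $\Lambda(0)=0$ and $\Lambda(1)=1$. (A positive response is first replaced by its logarithm.)

A.2 $\varepsilon$ is independent of $X$. It has a positive $C^\infty$ density $f$, all of whose derivatives are integrable.

A.3 $m$ is bounded. A nondegenerate compact interval $J\subset(0,1)$ is given, and on a neighborhood of $J$ the variable $r(X)$ has a density $p$ bounded away from zero.

A.4 $X$ has a density on $[0,1]^d$ bounded away from zero and infinity. The function $m$ belongs to $C^s$: its derivatives of order $\lceil s\rceil-1$ are Hölder with exponent $s-\lceil s\rceil+1$.

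Assumption A.3 is the usual requirement of a continuously distributed index. Under A.4 it holds, for example, when $m(x)=x_1+m_2(x_2,\dots,x_d)$ and $J$ is interior to the range of $r$, however rough $m_2$ is.

**A.2. Proof of Theorems 4.1 and 4.2.** In both theorems $k<\kappa$. In setting (B) we condition on $\hat r$, and may assume that its $L_{k+1}$ error is at most $\delta$. In setting (H) we argue along an arbitrary local sequence and drop the index $n$. Moving a constant from $m$ to $\varepsilon$, we may assume that $L(v_0)=0$.

Write $\xi\prec\zeta$, or $\xi=O_\prec(\zeta)$, if $P(|\xi|>n^\epsilon\zeta)=O(n^{-t})$ for all $\epsilon,t>0$. A bound on $\|h\|_j$ means a bound on the $C^j$ norm over every fixed compact set, or over $J$ for functions of $v$. Each stage uses the preceding bounds on a larger compact set, and there are finitely many stages. We always condition on the earlier blocks. If $h$ is smooth and $\eta\ge1/n$, the choice of $K$ gives

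$$\|\check h-h\|_0\prec\eta\quad\Longrightarrow\quad\|K_b*\check h-h\|_j\prec b^{-j}\eta\quad\text{for every }j. \tag{11}$$

LEMMA A.1. *In both settings $\|V-r(X)\|_{L_{k+1}}\le C\delta$, and in setting (H) this bound holds pointwise. Suppose that $\sup|\partial_v^j\Psi|\prec a^{-j}$ for $j\le M+1$. Put $\zeta=\sup_x|E[\partial_v\Psi(Y,V)\mid X=x]|$ in setting (H), and $\zeta=0$ in setting (B). Then*

$$\mathbb S\Psi-\mathbb P_n\Psi(Y,V)\prec n^{-1/2}(a+\zeta),\qquad\mathbb S\Psi-E\Psi(Y,V)\prec n^{-1/2}(1+\zeta).$$

*The bounds are uniform over the families of functions used in Section 3, with indices in compact sets.*

LEMMA A.2. *Put $\delta_1=b^{-3}\delta$. The starting values satisfy $\|\check\Lambda-\Lambda\|_0\prec\delta_1$ and $\|\tilde L-L\|_j\prec b^{-j}\delta_1$. Outside an event of probability $O(n^{-t})$ for every $t$, we have $w\ge0$ and $|w^{(j)}|\le C_ja^{-j}$. Uniformly over $C^1$ functions $h$ vanishing outside $J$,*

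$$E[w(V)h(V)]=\int h(v)\,dv+O_\prec(a\|h\|_1). \tag{12}$$

*For a fixed distribution, $w(V)\to1/p(r(X))$ in probability on $\{r(X)\in J\}$.*

LEMMA A.3. *Suppose that a round starts from $\|\check\Lambda-\Lambda\|_0\prec\eta$, where $n^{-1/2}\le\eta\le\delta_1$. Then $\|\tilde\Lambda-\Lambda\|_1+\|\hat F-F\|_{k+2}+\|\tilde L-L\|_{k+2}\prec\rho^3$. Uniformly on compact sets, the output of the round equals*

$$\Lambda(y)+(\mathbb P_n-P)\Psi_{\tilde\Lambda(y)}(Y,V)+O_\prec(a^{1/2}\eta), \tag{13}$$

*and the middle term is $O_\prec(n^{-1/2})$.*

By Lemmas A.2 and A.3, we may start from $\eta=\delta_1$, and each round replaces $\eta$ by $\max(n^{-1/2},a^{1/2}\eta)$. Since $a^M\le1/n$, the last round starts from $\eta=n^{-1/2}$. Its remainder in (13) is therefore $o_p(n^{-1/2})$.

By (4), $\Psi_{\tilde\Lambda(y)}$ is the sum of a bounded Lipschitz function of $y$ and of $1(Y\le y)$ times another such function. With probability tending to one, the bounds depend only on the limiting triple and the law of $X$. These functions therefore form a bounded class with $L_2$ bracketing numbers $O(\epsilon^{-2})$, and so do the $\psi_y$.

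For such a class, the bracketing maximal inequality [van der Vaart (1998), Lemma 19.34] bounds the expected supremum of the empirical process by a constant. The bound tends to zero if the $L_2$ norms of the members tend to zero uniformly. The first statement gives (10).

For a fixed distribution, Lemmas A.2 and A.3 and the continuity in Proposition 2.2 give $\Psi_{\tilde\Lambda(y)}(Y,V)\to\psi_y$ in $L_2$, uniformly in $y\in\mathcal Y$. The second statement then lets us replace $\Psi_{\tilde\Lambda(y)}$ by $\psi_y$ in (13). The class $\{\psi_y\}$ is Donsker, and the last block omits only $o(n)$ observations. This proves (9) and the weak convergence. $\square$

**A.3. Proofs of the propositions and lemmas.** Let $\phi$ be the characteristic function of $\varepsilon$. It decreases faster than any power, and the Fourier transform of $Q(D)f$ is $Q(-ix)\phi(x)$. Since $\phi\ne0$ near zero, $Q(D)f=0$ forces $Q=0$.

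PROOF OF PROPOSITION 2.1. A constant $Q$ cannot solve (2), so $\kappa\ge2$. Affine invariance is immediate.

(i) The equation gives $\phi'(x)=iQ(-ix)\phi(x)$, so $\phi$ is the exponential of a polynomial. By the theorem of Marcinkiewicz (1939), such a characteristic function belongs to a normal law.

(ii) For $\deg Q=1$, (2) says that $f'/f$ is a nonconstant affine function of $t$ or of $e^{\alpha t}$. The densities with this property are the stated ones.

(iii) Solutions of (2) are entire, because the equation is linear with entire coefficients and a constant leading coefficient. Now let $f$ be even and $Q(D)f=e^{\alpha t}f$. Then $Q(-D)f=e^{-\alpha t}f$, so

$$f=e^{\alpha t}Q(-D)f=Q(\alpha-D)(e^{\alpha t}f)=Q(\alpha-D)Q(D)f .$$

Hence $Q(\alpha-z)Q(z)\equiv1$ and $Q$ is constant, a contradiction.

(iv) We may take $\phi(x)=\Gamma(1+ix)^j$, which is not normal. The second equation in (2) says that $\alpha>-1$ and that $\{\Gamma(1+\alpha+z)/\Gamma(1+z)\}^j$ is a polynomial. By Stirling's formula its degree is $\alpha j$, so $\alpha>0$. It has a pole at $-1-\alpha$ unless $\alpha$ is an integer, and $\alpha=1$ does give a polynomial. $\square$

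PROOF OF PROPOSITION 2.2. *Step 1: only constants lie in all the spans.* Let $\mathcal Q$ be the span of $q_0,\dots,q_{k-1}$. These functions are linearly independent on $\mathbb R$, and hence on some compact interval. So $\Pi_v$ is well defined and smooth in $v\in J$ when $A$ is large.

Let $E_A$ consist of the $h\in\mathcal Q(\cdot-L(v_0))$ that agree on $(-A,A)$ with an element of $\mathcal Q(\cdot-L(v))$ for every $v\in J$. These finite-dimensional spaces decrease in $A$, so they equal their intersection $E_\infty$ for large $A$. If $f$ is analytic, both conclusions hold for every $A>0$.

Let $h\in E_\infty$. For each $v$, the element that agrees with $h$ is unique, so it does not depend on $A$. Thus $h(\cdot+\mu)\in\mathcal Q$ for all $\mu\in L(J)$. Differentiating in $\mu$ shows that $h_0=h(\cdot+L(v_0))$ and all its derivatives lie in $\mathcal Q$.

Suppose that $h$ is not constant. The complex span of $1,h_0,h_0',\dots$ is then $D$-invariant, with finite dimension at least two. Either $D$ is nilpotent on it, and it contains the function $t$, or it contains $e^{\alpha t}$ for some complex $\alpha\ne0$. In the first case, or if $\alpha$ is real, (2) holds with $\deg Q\le k-1$. This contradicts $k<\kappa$.

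It remains to exclude $Q(D)f=e^{\alpha t}f$ with complex $Q$ and $\theta=2\,\mathrm{Im}\,\alpha\ne0$. Conjugation gives $\bar Q(D)f=e^{-i\theta t}Q(D)f$, and therefore

$$\bar Q(-ix)\,\phi(x)=Q(-i(x-\theta))\,\phi(x-\theta).$$

The two polynomials have the same degree, and their leading coefficients have the same modulus. Choose $x_0$ with $\phi(x_0)\ne0$ such that neither polynomial vanishes on $x_0+\theta\mathbb Z$. Then the ratios $|\phi(x_0+l\theta)/\phi(x_0+(l-1)\theta)|$ are positive and equal to $1+O(1/l)$. So $|\phi(x_0+l\theta)|\ge cl^{-C}$, which contradicts the rapid decrease of $\phi$. Hence $E_\infty$ consists of the constants.

*Step 2: inversion.* On $L_2(\chi)$, the operator $B$ is compact and self-adjoint, with $0\le B\le\mathrm{Id}$. If $Bh=h$, then $\Pi_vh=h$ for almost every $v\in J$, and by continuity for all $v\in J$. Step 1 shows that $h$ is constant. Since $B1=1$, it follows that $\|B_0\|<1$.

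Thus $R=B_0+B_0(\mathrm{Id}-B_0)^{-1}B_0$ exists and has a smooth kernel. For functions on $\mathbb R$ we have $(\mathrm{Id}+R)(\mathrm{Id}-B_0)=\mathrm{Id}$ and $R1=0$. Define

$$\mathcal TS=(\mathrm{Id}+R)\int(\mathrm{Id}-\Pi_v)\,\partial S(\cdot,v)\,\omega(v)\,dv .$$

Let $U(z,v)=f(z-L(v))S(z,v)$. Integration by parts in $v$ and the definition of $\mathcal K$ give

$$\int\mathcal A_vU(\cdot,v)\,dv=\mathcal N\Big[z\mapsto\int_0^z\mathcal TS\Big].$$

The operator $\partial$ annihilates every function of $z-L(v)$. So if $S=u(z)+(g/f)(z-L(v))$, then

$$\mathcal TS=(\mathrm{Id}+R)(\mathrm{Id}-B)u'=u'-\int u'\chi,$$

which proves (6). If $S=c(v)q_{j-1}(z-L(v))$ with $1\le j\le k$, then $\partial S(\cdot,v)$ lies in the range of $\Pi_v$, so $\mathcal TS=0$. As the smooth function $c$ is arbitrary, (5) follows.

These identities use only that $F'$ and $L'$ are positive, that the Gram matrices are invertible, and that $\|B_0\|<1$. All of these conditions are open. The $j$th $v$-derivatives of the coefficients in (4) involve at most $k+1+j$ derivatives of $F$ and $2+j$ derivatives of $L$. This gives the last assertions. $\square$

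PROOF OF LEMMA A.1. In setting (B) only Hoeffding's inequality is needed, so consider setting (H). Imagine the auxiliary block continued indefinitely. The actual block suffices except with probability $O(n^{-t})$ for every $t$, since each cube expects at least $cN\log^2n$ points. With this convention the fits are i.i.d., independent across cubes, and bounded by $C\log n$.

By A.4, each Gram matrix is bounded below by a constant, except with probability $Ce^{-cN}$. On that event the conditional bias given the covariates is $O(\ell^s)$, because $r\in C^s$. Hence $\|\bar r-r\|_\infty\le C\delta$. Hoeffding's inequality gives $\|\hat r_l-\bar r\|_\infty\prec\rho$.

Let $Z(x,y)$ be the summand in (8) minus $\Psi(y,\bar r(x))$. Since $\rho^2a^{-2}=\rho a$, Taylor's formula gives, uniformly,

$$Z(x,y)=\partial_v\Psi(y,\bar r(x))\,(\hat r_1-\bar r)(x)+O_\prec(\rho a).$$

Thus $Z\prec\rho/a\le a$. Conditioning on the fits, we obtain $(\mathbb P_n-P)Z\prec n^{-1/2}a$.

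Next, $PZ$ is a sum of $\ell^{-d}$ independent terms, one for each cube, and each is $O_\prec(\ell^d\rho(\zeta+a))$. Given $\hat r_0$, the expectation of the summand in (8) over the other fits is the Taylor polynomial of $\Psi(y,\cdot)$ at $\hat r_0(x)$, evaluated at $\bar r(x)$. So $E(PZ)\prec(\rho/a)^{M+1}\le1/n$. All terms are bounded by a power of $n$, so truncation and Hoeffding's inequality give

$$PZ\prec\ell^{d/2}\rho\,(\zeta+a)+1/n\prec n^{-1/2}(\zeta+a).$$

This proves the first bound. The second follows from $(\mathbb P_n-P)\Psi\prec n^{-1/2}$.

For uniformity, take a union bound over a grid of indices of mesh $n^{-3}$. The functions and their $v$-derivatives are Lipschitz in the index with constant $O(n)$, apart from indicators $1(Y\le y)$. Only $O_\prec(1)$ responses fall between neighboring grid values of $y$. $\square$

PROOF OF LEMMA A.2. For every interval $J_0$ of length at least $a$ in a fixed small neighborhood of $J$,

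$$P(V\in J_0)\ge c|J_0|. \tag{14}$$

This follows from A.3, because $P(|V-r(X)|>a/4)\le C\delta^2/a^2=o(a)$. Along a local sequence we also use $\|m_n-m\|_\infty\le\rho=o(a)$.

Let $\Sigma$ and $\sigma$ be the population moment matrix and vector of the local polynomial regression, in the variable $(V-v)/b$ and with weights $\beta((V-v)/b)$. By (14), the eigenvalues of $\Sigma$ are at least $cb$. Replace $H(y,r(X))$ by $H(y,V)$ and expand at $v$. This gives $\sigma=\Sigma\vartheta+O(\delta+b^{M+1})$, where $\vartheta$ is the bounded vector of scaled Taylor coefficients of $H(y,\cdot)$.

By Lemma A.1, the estimated moments have error $O_\prec(n^{-1/2}/b)$. Hence $\check H-H\prec b^{-2}\delta$, uniformly for $y$ in compact sets and $v$ near $J$. After smoothing, the first derivatives have error $O_\prec(\delta_1)$. Now (3) and (11) give the bounds for $\check\Lambda$ and $\tilde L$.

By (14), $E\beta_l(V)\ge ca$. By Lemma A.1, $\mathbb S\beta_l/E\beta_l(V)-1\prec n^{-1/2}a^{-2}\le a$. This gives the bounds on $w$, and also

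$$E[w(V)h(V)]=\sum_la\{1+O_\prec(a)\}\{h(al)+O(a\|h\|_1)\}.$$

The sum has $O(1/a)$ terms, so (12) follows.

Finally, $\mathbb S\beta_l=E\beta_l(r(X))+O_\prec(\delta/a)$, where $\delta/a\le\rho a$. By Lebesgue's differentiation theorem, $w(v)\to1/p(v)$ in probability for almost every $v\in J$. Also $|w(V)-w(r(X))|\le C|V-r(X)|/a\to0$ in probability. $\square$

PROOF OF LEMMA A.3. Put $\eta_1=b^{-k-1}\eta=a^{-1/2}\eta$. By (7),

$$b^{-k-3}\delta_1\le\rho^3,\qquad\delta_1^{k+1}\le\rho\,n^{-1/2}. \tag{15}$$

By (11), $\|\tilde\Lambda-\Lambda\|_j\prec b^{-j}\eta$. So $\tilde\Lambda^{-1}$ exists on any given compact set. The smooth function $u=\Lambda\circ\tilde\Lambda^{-1}-\mathrm{id}$ satisfies $\|u\|_0\prec\eta$ and $\mathcal Nu=u$. Since $\Lambda=\tilde\Lambda+u\circ\tilde\Lambda$, the error of the output is $(\hat u-u)\circ\tilde\Lambda$.

*Step 1: the residual distribution.* On $\{V\in J\}$ put

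$$W=\tilde L(V),\qquad\Delta=m(X)-W,\qquad\bar\Delta=|V-r(X)|+\delta+\|\tilde L-L\|_0 .$$

Then $|\Delta|\le C\bar\Delta$, $\bar\Delta$ is bounded, and $\|\bar\Delta\|_{L_{k+1}}\prec\delta_1$. Let $G$ be the law of $\Delta$ under the weight $\omega(V)/E\omega(V)$, and let $F^*=F*G$. We estimate $F^*$ rather than $F$. This is essential, because $\|F^*-F\|_j$ is only known to be $O_\prec(\delta_1)$.

The population version of $\hat F$ is $K_b$ convolved with

$$t\mapsto E\big[\omega(V)F(t-\Delta+u(t+W))\big]/E\omega(V)=F^*(t)+O_\prec(\eta).$$

Apply Lemma A.1, with $\zeta\prec1/b$, to $b^j$ times the $j$th $t$-derivative of the summand. With (11), this shows that $g=F^*-\hat F$ satisfies

$$\|g\|_j\prec b^{-j-1}\eta\qquad\text{for every }j. \tag{16}$$

By (15) and Lemma A.2, the first claim of the lemma follows. Also $\|\hat F\|_{k+2+j}+\|\tilde L\|_{k+2+j}\prec b^{-j}$. Thus Proposition 2.2 applies to $(\hat F,\tilde L)$, and $\sup|\partial_v^j\Psi_z|\prec a^{-j}$.

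*Step 2: expansion around $F^*$.* Define $c_0=1$ and $c_j=c_j(\Delta)$ by the identity of formal power series

$$\sum_jc_jx^j=e^{-\Delta x}\Big/\int e^{-\xi x}\,dG(\xi).$$

The absolute moments of $G$ of order $i\le k+1$ are at most $C\bar\Delta^i$, so $|c_j|\le C\bar\Delta^j$ for $j\le k$. Expand $F^{*(j)}(t)=\int F^{(j)}(t-\xi)\,dG(\xi)$ to order $k-j$ in $\xi$, and compare with the Taylor expansion of $F(t-\Delta)$. This gives

$$F(t-\Delta)=\sum_{j=0}^kc_jF^{*(j)}(t)+O(\bar\Delta^{k+1}).$$

Let $U(z)=1\{Y\le\tilde\Lambda^{-1}(z)\}-\hat F(z-W)$. Take $t=z+u(z)-W$ and use (16). With $\hat f=\hat F'$, we obtain

$$\begin{aligned}E[U(z)\mid X]={}&\hat f(z-W)u(z)+g(z-W)+\sum_{j=1}^kc_j\hat F^{(j)}(z-W)\\&+O_\prec\big(\bar\Delta^{k+1}+\bar\Delta\eta_1+\eta_1^2\big).\end{aligned} \tag{17}$$

*Step 3: the mean of the update.* Apply $w(V)\hat{\mathcal A}_V$ to (17). By (5), the sum over $j$ disappears for each value of $X$, however irregular the $c_j$ are. The first two terms give $w(V)h_z(V)$, where

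$$h_z(v)=\hat{\mathcal A}_v\big[\hat f(\cdot-\tilde L(v))u+g(\cdot-\tilde L(v))\big](z).$$

We have $\|h_z\|_1\prec\eta_1$, and $\int h_z=u(z)$ by (6). So (12) and (15) give

$$E\Psi_z(Y,V)=u(z)+O_\prec(a\eta_1+\delta_1^{k+1})=u(z)+O_\prec(a^{1/2}\eta).$$

*Step 4: replacing $\mathbb S$ by an ordinary average.* In setting (H), differentiate $\Psi_z$ in $v$. When the derivative falls on $\hat F(\cdot-\tilde L(v))$, the result is zero by (5). When it falls on $w(v)\hat{\mathcal A}_v$, the conditional mean is $O_\prec(a^{-1}(\delta_1+\eta_1))$ by (17), since here $\bar\Delta\prec\delta_1$ pointwise. Hence $\zeta\prec a$.

In both settings, Lemma A.1 now gives $\hat u(z)=\mathbb P_n\Psi_z(Y,V)+O_\prec(an^{-1/2})$ and $(\mathbb P_n-P)\Psi_z\prec n^{-1/2}$. Together with Step 3, this proves (13). $\square$

## APPENDIX B: LOWER BOUND

**B.1. Assumption.** Put $\|h\|_*^2=\int h^2/f$.

B.1 For some $t_0>0$ and every $j\ge0$, $\sup_{|t|\le t_0}\|f^{(j)}(\cdot+t)\|_*<\infty$.

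Direct calculation verifies this for normal and log-gamma densities. It is preserved under convolution, by the Cauchy–Schwarz inequality. So it holds for all the laws of finite order in the table.

**B.2. Proof of Theorem 4.3.**

*Step 1: a direction that heterogeneity can imitate.* If $f$ is normal, put $u_0(z)=z^2$ and $g_0(t)=-t^2f(t)$. Otherwise, by Proposition 2.1(i), $Q(D)f=e^{\alpha t}f$ for some $Q$ of degree $\kappa-1$. In that case put $u_0(z)=e^{\alpha z}$ and $g_0=0$. In both cases there are continuous functions $c_j$ such that

$$f(t)u_0(t+\mu)+g_0(t)+\sum_{j=1}^\kappa c_j(\mu)f^{(j-1)}(t)=0\qquad\text{for all }t,\mu .$$

Since $u_0$ is strictly convex and $\Lambda(y)\notin\{0,1\}$, the number $e_y=\mathcal Nu_0(\Lambda(y))$ is not zero. Given the constant $t$ of the theorem, choose $t_1>2t/|e_y|$. Put $\tau=t_1n^{-1/2}$ and $\epsilon=1/(6t_1)$.

Multiply $u_0$ and $g_0$ by a smooth cutoff that has bounded derivative and equals one on a large interval containing $0$, $1$ and $\Lambda(y)$. Call the results $u$ and $g$. Both $f\,u_0(\cdot+\mu)$ and $g_0$ are linear combinations of derivatives of $f$, with coefficients bounded on the range of $m$. By B.1 and dominated convergence, the interval can be taken so large that

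$$\Big\|\{f\,u(\cdot+\mu)+g\}'+\sum_{j=1}^\kappa c_j(\mu)f^{(j)}\Big\|_*\le\epsilon\qquad\text{for all }\mu\text{ in the range of }m. \tag{18}$$

*Step 2: two priors.* Choose $\sigma>0$ with $s\{\sigma+(1+\sigma)/d\}<1/(2\kappa)$. In this appendix put $\delta=n^{-1/(2\kappa)}\log n$. Partition $[0,1]^d$ into cubes $C_\nu$ with centers $x_\nu$ and side $\ell\asymp n^{-(1+\sigma)/d}$.

Let $\varphi_\nu$ be a smooth function with values in $[0,1]$, supported in $C_\nu$. We take it equal to one outside a boundary layer of width $n^{-\sigma}\ell$, with $j$th derivatives $O((n^{-\sigma}\ell)^{-j})$. For $|\xi_\nu|\le1$, put

$$m_\xi=m+\delta\sum_\nu\xi_\nu\varphi_\nu .$$

Then $\|m_\xi-m\|_{C^s}\le C\delta(n^{-\sigma}\ell)^{-s}\to0$.

Let $G_0$ put mass $1/2$ at zero and equal masses at $\kappa$ other fixed points of $[-1,1]$. Let $G_\nu$ be the signed measure of total mass one on the same points such that

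$$\frac{(-\delta)^j}{j!}\int\xi^j\,d(G_\nu-G_0)(\xi)=\tau c_j(m(x_\nu)),\qquad1\le j\le\kappa. \tag{19}$$

This is a Vandermonde system, and the total variation of $G_\nu-G_0$ is $O(\tau\delta^{-\kappa})=o(1)$. So $G_\nu$ is a probability measure for large $n$. Consider the following two hypotheses, with independent $\xi_\nu$ in both.

- $H_0$: the triple is $(\Lambda,m_\xi,f)$, and $\xi_\nu\sim G_0$.
- $H_1$: the triple is $(\Lambda+\tau u\circ\Lambda,\ m_\xi,\ f+\tau g')$, and $\xi_\nu\sim G_\nu$.

Under $H_1$, the normalization in A.1 is restored by an affine change that differs from the identity by $O(\tau)$. It does not alter the law of the data. The normalized transformation at $y$ is then $\Lambda(y)+\tau e_y+O(\tau^2)$, which is more than $2tn^{-1/2}$ from $\Lambda(y)$ for large $n$. Any sequence of triples drawn from the two hypotheses is a local sequence with the properties stated in the theorem.

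*Step 3: comparison within a cube.* Condition on the covariates and work with $Z_i=\Lambda(Y_i)$. The cubes are independent under both hypotheses. Since $n\ell^d\asymp n^{-\sigma}$, with probability tending to one no cube contains more than $N_0=\lceil2/\sigma\rceil$ points. Call a nonempty cube *simple* if it contains exactly one point and $\varphi_\nu=1$ at that point. The number of other nonempty cubes is $O_p(n^{1-\sigma})$.

Consider a cube with points $x_1,\dots,x_N$, where $N\le N_0$. Put

$$\pi_\theta(z)=\prod_{i=1}^Nf\big(z_i-m(x_i)-\theta\varphi_\nu(x_i)\big),$$

and let $\pi^1_\theta$ be the corresponding density under $H_1$. The two mixture densities are $p_0=\int\pi_{\delta\xi}\,dG_0$ and $p_1=\int\pi^1_{\delta\xi}\,dG_\nu$. Because $p_0\ge\pi_0/2$, their $\chi^2$ divergence is at most $2\|p_1-p_0\|^2$, where the norm is that of $L_2(1/\pi_0)$. Write

$$p_1-p_0=\int(\pi^1_{\delta\xi}-\pi_{\delta\xi})\,dG_\nu+\int\pi_{\delta\xi}\,d(G_\nu-G_0). \tag{20}$$

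A factor $f(z-\mu)$ of $\pi_\theta$ becomes, in $\pi^1_\theta$,

$$f(z-\mu)+\tau\,\partial_z\{f(z-\mu)u(z)+g(z-\mu)\}+O(\tau^2),$$

and it is unchanged outside a fixed compact set. By B.1 and telescoping, the first term of (20) has norm $O(\tau)$.

By Taylor's formula, B.1 and (19), the second term equals

$$\tau\sum_{j=1}^\kappa c_j(m(x_\nu))\,(-\partial_\theta)^j\pi_\theta\big|_{\theta=0},$$

up to a remainder of norm $O(\delta^{\kappa+1}\cdot\tau\delta^{-\kappa})=o(\tau)$. Hence every cube has $\chi^2$ divergence $O(\tau^2)$.

In a simple cube, $(-\partial_\theta)^j\pi_\theta|_{\theta=0}=f^{(j)}(z-m(x_1))$, and $m(x_\nu)-m(x_1)\to0$ uniformly. So (20) is $\tau$ times the function in (18), with $\mu=m(x_1)$ and evaluated at $z-\mu$, up to an error of norm $o(\tau)$. The divergence of a simple cube is therefore at most $2\tau^2(\epsilon+o(1))^2$.

*Step 4: conclusion.* The divergences of all the cubes sum to at most

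$$2n\tau^2\epsilon^2+o_p(1)=1/18+o_p(1).$$

The total variation distance between product measures is at most the square root of this sum. Averaging over the covariates shows that the two mixtures are at distance at most $1/4$ for large $n$.

The two values of the transformation at $y$ are more than $2tn^{-1/2}$ apart. So under one of the mixtures, $T_n$ misses its target by more than $tn^{-1/2}$ with probability at least $3/8$. The same then holds for some triple in the support of that prior. Choosing such a triple for each large $n$ gives the required local sequence. $\square$

## REFERENCES

Aronow, P. M. and Lopatto, P. (2026). Nearly-minimax variance estimation under rough random design. arXiv:2607.13170.

Bonhomme, S., Jochmans, K. and Weidner, M. (2026). Orthogonal moments in likelihood models. arXiv:2609.31561.

Box, G. E. P. and Cox, D. R. (1964). An analysis of transformations. *J. Roy. Statist. Soc. Ser. B* **26** 211–252.

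Chen, S. (2002). Rank estimation of transformation models. *Econometrica* **70** 1683–1697.

Chiappori, P.-A., Komunjer, I. and Kristensen, D. (2015). Nonparametric identification and estimation of transformation models. *J. Econometrics* **188** 22–39.

Colling, B. and Van Keilegom, I. (2019). Estimation of fully nonparametric transformation models. *Bernoulli* **25** 3762–3795.

Ekeland, I., Heckman, J. J. and Nesheim, L. (2004). Identification and estimation of hedonic models. *J. Political Economy* **112** S60–S109.

Elbers, C. and Ridder, G. (1982). True and spurious duration dependence: The identifiability of the proportional hazard model. *Rev. Econom. Stud.* **49** 403–409.

Horowitz, J. L. (1996). Semiparametric estimation of a regression model with an unknown transformation of the dependent variable. *Econometrica* **64** 103–137.

Horowitz, J. L. and Mammen, E. (2007). Rate-optimal estimation for a general class of nonparametric regression models with unknown link functions. *Ann. Statist.* **35** 2589–2619.

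Jin, J., Mackey, L. and Syrgkanis, V. (2025). It's hard to be normal: The impact of noise on structure-agnostic estimation. arXiv:2507.02275.

Koltchinskii, V. and Li, M. (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.

Linton, O., Sperlich, S. and Van Keilegom, I. (2008). Estimation of a semiparametric transformation model. *Ann. Statist.* **36** 686–718.

Mackey, L., Syrgkanis, V. and Zadik, I. (2018). Orthogonal machine learning: Power and limitations. In *Proc. 35th International Conference on Machine Learning*.

Marcinkiewicz, J. (1939). Sur une propriété de la loi de Gauss. *Math. Z.* **44** 612–618.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* **2** 335–421.

van de Geer, S. (2000). *Empirical Processes in M-Estimation.* Cambridge Univ. Press.

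van der Vaart, A. W. (1998). *Asymptotic Statistics.* Cambridge Univ. Press.

Wang, L., Brown, L. D., Cai, T. T. and Levine, M. (2008). Effect of mean on variance function estimation in nonparametric regression. *Ann. Statist.* **36** 646–664.

Waterman, R. P. and Lindsay, B. G. (1996). Projected score methods for approximating conditional scores. *Biometrika* **83** 1–13.
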